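\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sign}{sign}

\title{Splitting methods of arbitrary order\\ with forward steps and quasi-polynomial length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Splitting methods advance a differential equation using only the flows of its parts. This suits stiff matrix equations, whose linear flow preserves the rank. Two obstacles stand in the way of high order. The known constructions of order $p$ use exponentially many flows, and real coefficients force backward steps, which are unstable for parabolic problems. Complex coefficients with positive real part avoid such steps, but such methods have been known only up to a finite order.

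We remove both obstacles. For every $p$, there is a real splitting method of order $p$ with $\exp(O(\log^2 p))$ flows, and the total duration of its backward steps can be made arbitrarily small. There is also a method of order $p$ with $\exp(O(\log^2 p))$ flows whose coefficients all lie in any prescribed sector around the positive real axis. The main tool is a composition that doubles the order of any method at polynomial cost. As a consequence, the cost of splitting a Schr\"odinger equation to accuracy $\varepsilon$ grows like $\exp(O((\log\log(1/\varepsilon))^2))$ instead of $\exp(O(\sqrt{\log(1/\varepsilon)}))$. We also obtain low-rank splittings of every order for linear parabolic matrix equations.
\end{abstract}

\section{Introduction}

We study time integrators of high order for stiff problems whose vector field is a sum of simpler parts. A model case is the Sylvester-like equation
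\begin{equation}\label{eq:model}
\dot X(t)=\cL X(t)+\cG(X(t)),\qquad \cL X=AX+XB,
\end{equation}
where the large matrices $A$ and $B$ cause the stiffness and $X(t)$ is to be stored in low-rank form. The flow $X\mapsto e^{tA}Xe^{tB}$ of the stiff part preserves the rank. A splitting method accesses $\cL$ only through this flow, so the stiff part causes no growth in rank.

Low-rank splittings of Lie--Trotter and Strang type are analyzed in \cite{OPW,SG}. Carrel and Vandereycken \cite{CV} found their errors too large in practice and proposed projected exponential methods of order one and two instead. These require Krylov spaces whose dimension grows with the number of stages. The authors of \cite{CV} identify this growth as the barrier to higher order, and they name stiff Schr\"odinger equations as a further target.

Splitting methods of high order need no such spaces, but they have two classical defects. First, the general constructions of order $p$ use a number of flows that is exponential in $p$. Second, every real method of order three or more runs each flow backward at some point. Complex steps with positive real part are stable for parabolic problems, but it has not been known whether they reach every order.

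In this paper, we show that neither defect is intrinsic. Order $p$ can be reached with a quasi-polynomial number of flows, either with real steps or with complex steps that point almost exactly forward in time. The results concern splitting methods in general and are not restricted to \eqref{eq:model}.

\section{Notations and preliminaries}

Let $m\ge2$. We work with formal power series with complex coefficients in non-commuting variables $F_1,\dots,F_m$, and we put $F=F_1+\dots+F_m$. The homogeneous part of degree $k$ of a series $P$ is $P_k$. We write $P\equiv_nQ$ if $P$ and $Q$ agree in all degrees less than $n$. Further,
\[
\ad_PQ=PQ-QP,\qquad \Ad_PQ=PQP^{-1},\qquad \Sigma_\theta=\{z\in\C\setminus\{0\}:|\arg z|\le\theta\}\cup\{0\}.
\]
The letter $C$ denotes absolute constants whose value may change.

\subsection{Splitting methods}

\begin{definition}[Order, length and variation]
A \emph{splitting method of order $p\ge1$} is a product
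\[
S=e^{a_1F_{j_1}}e^{a_2F_{j_2}}\cdots e^{a_sF_{j_s}},\qquad a_i\in\C,
\]
such that $S\equiv_{p+1}e^F$. Its \emph{length} is $s$ and its \emph{variation} is $V(S)=\max_j\sum_{i:\,j_i=j}|a_i|$. We write $S(h)$ for the product in which every coefficient is multiplied by $h$.
\end{definition}

This is the classical notion of order. By the Lie series formalism, it covers nonlinear vector fields as well as linear operators \cite[Chap.~III]{HLW}; complex coefficients then require analytic vector fields. The coefficients attached to each $F_j$ sum to one. Hence $V(S)\ge1$, and $V(S)\le1/\cos\theta$ if all coefficients lie in $\Sigma_\theta$ with $\theta<\pi/2$.

\subsubsection*{Length}
The Lie--Trotter method $e^{F_1}\cdots e^{F_m}$ has order one. The triple jump \cite{CG,Suz90,Yos} reaches an even order $p$ with $3^{p/2-1}$ Strang steps, and Suzuki's fractal method \cite{Suz90,Suz91} uses $5^{p/2-1}$. Shorter methods have been found for individual orders by solving the order conditions numerically; see the survey \cite{BCM}. The number of these conditions is exponential in $p$, and we know of no earlier family of subexponential length. Linear combinations of products reach order $p$ with polynomial cost \cite{LKW}, but they are not products and in general preserve neither rank nor unitarity.

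\subsubsection*{Backward steps}
A real method of order at least three has negative coefficients \cite{Sheng,Suz91,GK}. Castella, Chartier, Descombes and Vilmart \cite{CCDV} and Hansen and Ostermann \cite{HO} introduced methods for parabolic problems whose coefficients have positive real part, reaching order $14$. Blanes, Casas, Chartier and Murua \cite{BCCM} showed that this recursive technique stops at $14$, and they built a method of order $16$. Beauchard, Laurent and Marbach \cite{BLM} proved that every order is attainable with positive steps for one operator, if the other may take unrestricted complex steps.

\subsection{Three tools}

\begin{lemma}[Growth of polynomials]\label{lem:growth}
Let $g$ be a complex polynomial of degree at most $k$. For $|\gamma|\le1$ and $|\tau|\le1$,
\begin{align}
|\gamma^kg(\gamma)|&\le(30|\gamma|)^k\max_{x\in[1/2,1]}|x^kg(x)|,\label{eq:g1}\\
|g(\tau)|&\le19^k\max_{t\in[1/3,2/3]}|g(t)|.\label{eq:g2}
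\end{align}
\end{lemma}

\begin{proof}
By Bernstein's inequality, a polynomial of degree at most $k$ that is bounded by $1$ on $[-1,1]$ is bounded by $(R+\sqrt{R^2+1})^k\le(2R+1)^k$ on the disc of radius $R$. For \eqref{eq:g1}, use the variable $4\gamma-3$ with $R=7$, together with $|g(x)|\le2^k|x^kg(x)|$ on $[1/2,1]$. For \eqref{eq:g2}, use the variable $6\tau-3$ with $R=9$.
\end{proof}

The second tool is a theorem of Borsuk--Ulam type. Let $Y_{D,\nu}$ be the $(D+1)$-fold join of $\mathbb Z_\nu$. Its points consist of lengths $\ell_0,\dots,\ell_D\ge0$ with sum one and labels $r_0,\dots,r_D\in\mathbb Z_\nu$, where $r_b$ is ignored if $\ell_b=0$. The group $\mathbb Z_\nu$ acts by shifting all labels.

\begin{theorem}[B\'ar\'any, Shlosman and Sz\H ucs \cite{BSS}; see also {\cite[Chap.~6]{Mat}}]\label{thm:bss}
Let $\nu$ be prime and $D=d(\nu-1)$. Every continuous map $Y_{D,\nu}\to\R^d$ is constant on some orbit of $\mathbb Z_\nu$.
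\end{theorem}

The third tool is a weaker form of Kane's theorem on designs in path-connected spaces \cite{Kane}. A proof is given in Appendix~\ref{app}.

\begin{lemma}[Equal weights]\label{lem:design}
Let $X$ be compact and path-connected, let $v\colon X\to\R^M$ be continuous, and let $K\ge1$. Suppose that
\[
\max_X\phi\circ v\le K\max_X(-\phi\circ v)\qquad\text{for every linear }\phi\colon\R^M\to\R.
\]
Then, for every integer $\nu\ge4M^2(K+1)$, there are $x_1,\dots,x_\nu\in X$ with $\sum_iv(x_i)=0$.
\end{lemma}

\subsection{Contributions and outline}

We prove three existence results, each for every order $p$.
\begin{itemize}
\item There is a real method of length $m\exp(O(\log^2p))$ whose variation is at most $1+\varepsilon$, for any fixed $\varepsilon>0$ (Theorem~\ref{thm:real}).
\item There is a method with equal positive steps for $F_1$ whose other steps are arbitrarily small relative perturbations of the same value (Theorem~\ref{thm:forward}). In particular, there is no order barrier for coefficients with positive real part.
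\item For fixed $m$ and $\theta>0$, there is a method of length $\exp(O(\log^2p))$ with all coefficients in $\Sigma_\theta$ (Theorem~\ref{thm:sector}).
\end{itemize}
The classical recursions gain two orders per level. Ours doubles the order at each level. Up to twice the current order, the errors of the sub-steps simply add, so only $O(p^2)$ scalar equations have to be solved. We first solve them on average over a family of compositions, and then merge the family into a single composition.

Cho, Berry and Hsieh \cite{CBH} showed that randomization can double the order of a product formula on average. Our merging step adapts Alon's proof of the necklace splitting theorem \cite{Alon} to quantities that are not additive over intervals. Necklace splitting has also been used for dynamical decoupling \cite{KM}. The proof of Theorem~\ref{thm:forward} uses the control-theoretic viewpoint of \cite{BLM} and a symmetrization in the style of Sussmann \cite{Sus}.

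Section~\ref{sec:doubling} constructs the doubling and treats real coefficients. Section~\ref{sec:forward} treats forward steps. Section~\ref{sec:appl} derives error bounds for Schr\"odinger and Sylvester-like equations, and Section~\ref{sec:concl} lists limitations and open questions.

\section{Doubling the order}\label{sec:doubling}

\begin{definition}[Composition rule]
A \emph{rule} $\Gamma$ is a finite sequence of steps $(\gamma_i,\sigma_i)\in\C\times\{\pm1\}$ with $\sum_i\sigma_i\gamma_i=1$. Its \emph{midpoints} are
\[
\tau_i=\sum_{l<i}\sigma_l\gamma_l+\tfrac12\sigma_i\gamma_i .
\]
It acts on a method $S$ and on a polynomial $q(\gamma,\tau)$ by
\[
\Gamma[S]=S(\gamma_1)^{\sigma_1}S(\gamma_2)^{\sigma_2}\cdots,\qquad E_\Gamma(q)=\sum_i\sigma_i\,q(\gamma_i,\tau_i).
\]
\end{definition}

The inverse of a product of exponentials is such a product of the same length. Thus the length of $\Gamma[S]$ is that of $S$ times the number of steps of $\Gamma$, and $V(\Gamma[S])\le V(S)\sum_i|\gamma_i|$. For $n\ge2$, put
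\[
\cQ_n=\operatorname{span}_\C\{\gamma^k\tau^j:\ k\ge n,\ j\ge0,\ k+j<2n\},\qquad d=\dim\cQ_n=\tfrac12n(n+1).
\]

\subsection{Preliminary results}

\begin{lemma}[Conditions for doubling]\label{lem:double}
If $S\equiv_ne^F$ and $E_\Gamma=0$ on $\cQ_n$, then $\Gamma[S]\equiv_{2n}e^F$.
\end{lemma}

\begin{proof}
Write $S=e^{F/2}(1+R)e^{F/2}$, so that $R\equiv_n0$. A product containing two factors $R_k$ has degree at least $2n$. Hence, for $\sigma=\pm1$,
\[
S(\gamma)^\sigma\equiv_{2n}e^{\sigma\gamma F/2}\Big(1+\sigma\sum_{k\ge n}\gamma^kR_k\Big)e^{\sigma\gamma F/2}.
\]
Multiplying these expressions gives
\[
\Gamma[S]-e^F\equiv_{2n}\sum_i\sigma_i\sum_{k\ge n}\gamma_i^k\,e^{\tau_iF}R_k\,e^{(1-\tau_i)F}
=\sum_{k\ge n}\sum_{j\ge0}\frac{E_\Gamma(\gamma^k\tau^j)}{j!}\,(\ad_F^jR_k)\,e^F .
\]
The terms with $k+j<2n$ vanish by assumption, and the others have degree at least $2n$.
\end{proof}

The next lemma turns a cancellation on average into an exact one. It uses positive rescalings only, so it does not change the direction of any step. For $\ell>0$, let $\ell\,\Gamma$ be the sequence of steps $(\ell\gamma_i,\sigma_i)$.

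\begin{lemma}[Merging rules]\label{lem:merge}
Let $\nu$ be prime, and let $\Gamma_r$, $r\in\mathbb Z_\nu$, be rules with $\sum_rE_{\Gamma_r}=0$ on $\cQ_n$. Then there are at most $d\nu$ numbers $\ell_b>0$ with sum one, and labels $r_b$, such that the concatenation $\Gamma$ of the sequences $\ell_b\Gamma_{r_b}$ satisfies $E_\Gamma=0$ on $\cQ_n$.
\end{lemma}

\begin{proof}
Let $D=d(\nu-1)$. For a point of $Y_{D,\nu}$, put $t_b=\ell_0+\dots+\ell_{b-1}$. Define
\[
\mu(\ell,t)=(\ell^kt^j)_{k\ge n,\ k+j<2n}\in\R^d .
\]
Since $\mu(0,t)=0$, the sum $\sum_{b:\,r_b=0}\mu(\ell_b,t_b)$ is a continuous function on $Y_{D,\nu}$. Theorem~\ref{thm:bss} gives a point at which
\begin{equation}\label{eq:fair}
\sum_{b:\,r_b=r}\mu(\ell_b,t_b)\quad\text{does not depend on }r\in\mathbb Z_\nu .
\end{equation}
Let $\Gamma$ be the corresponding concatenation, with blocks of length zero omitted.

A step of $\Gamma_{r_b}$ with size $\gamma$ and midpoint $\tau$ becomes a step of $\Gamma$ with size $\ell_b\gamma$ and midpoint $t_b+\ell_b\tau$. Therefore
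\[
E_\Gamma(q)=\sum_bE_{\Gamma_{r_b}}(T_{\ell_b,t_b}q),\qquad (T_{\ell,t}q)(\gamma,\tau)=q(\ell\gamma,t+\ell\tau).
\]
The identity
\[
T_{\ell,t}(\gamma^k\tau^j)=\sum_{i=0}^j\binom ji\ell^{k+i}t^{j-i}\,\gamma^k\tau^i
\]
shows that $T_{\ell,t}$ maps $\cQ_n$ into itself and is a linear function of $\mu(\ell,t)$. By \eqref{eq:fair}, the operator $T=\sum_{b:\,r_b=r}T_{\ell_b,t_b}$ on $\cQ_n$ is the same for all $r$. Hence $E_\Gamma(q)=\sum_rE_{\Gamma_r}(Tq)=0$.
\end{proof}

With real steps, cancellation comes from the sign $\sigma$. With forward steps, it comes from the following bound, which says that the real part of a polynomial with a zero of high order cannot be almost nonnegative on a thin set. For $0<\rho\le1/60$, let
\[
Z_\rho=\{z\in\C:\operatorname{dist}(z,I)\le\rho\},\qquad I=[1/60,1].
\]

\begin{lemma}[Two-sided bound]\label{lem:twosided}
Let $n\ge4/\rho$ and $f\in\operatorname{span}_\C\{z^n,\dots,z^{2n-1}\}$. Then
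\[
\max_{Z_\rho}|\re f|\le12\,n\,e^{2/\rho}\max_{Z_\rho}(-\re f).
\]
\end{lemma}

\begin{proof}
By homogeneity, it suffices to assume that $u=1+\re f\ge0$ on $Z_\rho$ and to show that $u\le12ne^{2/\rho}$ there. For $x\in I$,
\[
u(x+\rho e^{i\varphi})=u(x)+\sum_{k=1}^{2n-1}\re(c_ke^{ik\varphi}),\qquad
c_k=\frac{\rho^kf^{(k)}(x)}{k!}=\frac1\pi\int_0^{2\pi}u(x+\rho e^{i\varphi})e^{-ik\varphi}\,d\varphi .
\]
Since $u\ge0$ has mean $u(x)$ on this circle, $|c_k|\le2u(x)$. This has two consequences. First, $u\le4n\,u(x)$ on the disc of radius $\rho$ around $x$. Second, $|u'(x)|\le2u(x)/\rho$ along $I$, so that $U=\max_Iu$ satisfies $U\le e^{2/\rho}u(1/60)$.

On the real axis, $\re f$ is $x^n$ times a polynomial of degree less than $n$, and $|\re f|\le U+1$ on $I$. By \eqref{eq:g1}, $|\re f(1/60)|\le2^{-n}(U+1)$. The assumption $n\ge4/\rho$ gives $2^{-n}e^{2/\rho}\le1/2$, and therefore
\[
U\le e^{2/\rho}\big(1+2^{-n}(U+1)\big)\le e^{2/\rho}+\tfrac12(U+1).
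\]
Thus $U\le3e^{2/\rho}$, and $u\le4nU\le12ne^{2/\rho}$ on $Z_\rho$.
\end{proof}

\subsection{Rules with polynomially many steps}

\begin{theorem}[Doubling rules]\label{thm:rules}
There is an absolute constant $C_0\ge1$ for which the following holds.
\begin{enumerate}
\item[(a)] Let $n\ge2$ and $0<\delta\le1/4$. There is a rule with $E_\Gamma=0$ on $\cQ_n$ that has at most $C_0n^6\delta^{-2}$ steps, with all $\gamma_i\ge0$ and $\sum_i\gamma_i\le1+2\delta$.
\item[(b)] Let $0<\theta<\pi/2$ and $n\ge240/\sin\theta$. There is a rule with $E_\Gamma=0$ on $\cQ_n$ that has at most $C_0n^9e^{240/\sin\theta}$ steps, with all $\sigma_i=1$ and all $\gamma_i\in\Sigma_\theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
We consider rules made of one large step and many small ones. The large step depends on a parameter $z\in Z$. The two cases are treated together, with the following data.
\begin{itemize}
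\item In case (a), let $Z=[-1,1]$ and $\rho=K=1$. The large step is $(\delta|z|,\sign z)$, where $\sign0=1$. We consider only $q\in\cQ_n$ with real coefficients, and we put $e_q(z,t)=\sign(z)\,q(\delta|z|,t)$.
\item In case (b), let $\delta=1/4$, $\rho=\sin\theta/60$, $Z=Z_\rho$ and $K=12ne^{2/\rho}$. The large step is $(\delta z,1)$. We consider all $q\in\cQ_n$, and we put $e_q(z,t)=\re q(\delta z,t)$.
\end{itemize}
In both cases the large step advances time by $\delta z$, and $|\delta z/2|\le1/6$.

\medskip\noindent\emph{Step 1: a family of rules.}
Let $X=Z\times[1/3,2/3]$ and
\[
N=\big\lceil8\cdot570^2K/(\rho\delta^2)\big\rceil .
\]
For $x=(z,t)\in X$, put $w_1=t-\delta z/2$ and $w_2=1-t-\delta z/2$. The rule $\Gamma_x$ consists of $N$ steps $(w_1/N,1)$, then the large step, then $N$ steps $(w_2/N,1)$.

The large step has midpoint $t$. We have $\re w_l\ge1/6$ and $|w_l|\le1$, and all midpoints lie in the closed unit disc. In case (a), all step sizes are nonnegative and their sum is $1-\delta z+\delta|z|\le1+2\delta$. In case (b), $Z\subset\Sigma_\theta$ and $|\operatorname{Im}w_l|\le\rho/8\le\tan\theta/6$, so all step sizes lie in $\Sigma_\theta$.

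\medskip\noindent\emph{Step 2: the large step dominates.}
Let $\norm q=\max_X|e_q|$. Then
\begin{equation}\label{eq:K}
\norm q\le K\max_X(-e_q).
\end{equation}
In case (a), this holds because $e_q$ is odd in $z$. In case (b), it is Lemma~\ref{lem:twosided} applied to $f=q(\delta\,\cdot\,,t)$ for each $t$.

Next, we claim that
\begin{equation}\label{eq:small}
|q(\delta\gamma,\tau)|\le\frac2\rho\,(570|\gamma|)^n\norm q\qquad\text{for }|\gamma|\le1,\ |\tau|\le1 .
\end{equation}
Fix $t\in[1/3,2/3]$ and let $f=q(\delta\,\cdot\,,t)$. In case (a), \eqref{eq:g1} gives $|f(\gamma)|\le(30|\gamma|)^n\norm q$. In case (b), the integral formula for $c_1$ in the proof of Lemma~\ref{lem:twosided}, with $\re f$ in place of $u$, gives $|f'|\le2\norm q/\rho$ on $[1/2,1]$. We apply \eqref{eq:g1} with $k=n-1$ to $f'$ and integrate from $0$ to $\gamma$. This gives $|f(\gamma)|\le(2/\rho)(30|\gamma|)^n\norm q$. In both cases, \eqref{eq:small} now follows from \eqref{eq:g2}, since $q$ has degree less than $n$ in $\tau$.

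The $2N$ small steps have size at most $1/N$. Since $N\delta\ge570$ and $n\ge2$, inequality \eqref{eq:small} yields
\begin{equation}\label{eq:fill}
\big|\re E_{\Gamma_x}(q)-e_q(x)\big|\le\frac{4N}\rho\Big(\frac{570}{N\delta}\Big)^2\norm q\le\frac{\norm q}{2K}.
\end{equation}

\medskip\noindent\emph{Step 3: cancellation on average.}
Let $v(x)$ be the vector of the values of $E_{\Gamma_x}$ on the monomial basis of $\cQ_n$. It lies in $\R^d$ in case (a) and in $\C^d=\R^{2d}$ in case (b). It is continuous in $x$; in case (a), this uses $q(0,\cdot)=0$. Every real linear functional of $v(x)$ has the form $\re E_{\Gamma_x}(q)$ for one of the polynomials $q$ under consideration. By \eqref{eq:K} and \eqref{eq:fill},
\[
\max_{x\in X}\re E_{\Gamma_x}(q)\le\tfrac32\norm q,\qquad
\max_{x\in X}\big(-\re E_{\Gamma_x}(q)\big)\ge\frac{\norm q}{2K}.
\]
Thus Lemma~\ref{lem:design} applies with $M\le2d$ and constant $3K$. By Bertrand's postulate, there is a prime $\nu$ with $64d^2K\le\nu\le130d^2K$. We obtain points $x_1,\dots,x_\nu\in X$ with $\sum_rE_{\Gamma_{x_r}}=0$ on $\cQ_n$.

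\medskip\noindent\emph{Step 4: merging.}
Lemma~\ref{lem:merge} gives a rule $\Gamma$ with $E_\Gamma=0$ on $\cQ_n$. The factors $\ell_b$ are positive and sum to one, so $\Gamma$ inherits the properties of the steps listed in Step~1. Its number of steps is at most
\[
d\nu(2N+1)\le C\,n^6K^2/(\rho\delta^2).
\]
This proves (a). For (b), insert $K^2=144n^2e^{240/\sin\theta}$ and $1/\rho\le n/4$.
\end{proof}

\subsection{Real splitting methods}

\begin{theorem}[Real methods of quasi-polynomial length]\label{thm:real}
Let $p\ge2$, $0<\varepsilon\le1$ and $J=\lfloor\log_2p\rfloor$. There is a splitting method of order $p$ with real coefficients, variation at most $1+\varepsilon$, and length at most
\[
m\,2^{3J^2}\,(CJ/\varepsilon)^{2J}.
\]
\end{theorem}

\begin{proof}
The Lie--Trotter method has length $m$ and variation one, and it satisfies $S\equiv_2e^F$. Apply successively the rules of Theorem~\ref{thm:rules}(a) with $n=2,4,\dots,2^J$ and $\delta=\varepsilon/(4J)$. By Lemma~\ref{lem:double}, the result agrees with $e^F$ in all degrees less than $2^{J+1}$, and $2^{J+1}>p$. Its variation is at most $(1+2\delta)^J\le e^{\varepsilon/2}\le1+\varepsilon$. Its length is at most
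\[
m\prod_{j=1}^JC_02^{6j}\delta^{-2}=m\,2^{3J^2}\big(128\,C_0J^2/\varepsilon^2\big)^J.\qedhere
\]
\end{proof}

For each operator, the backward steps of this method have total duration at most $\varepsilon/2$.

\begin{remark}\label{rem:limit}
A rule with $E_\Gamma=0$ on $\cQ_n$ has more than $n$ steps. Otherwise, the equations $\sum_i\sigma_i\gamma_i^k=0$ for $n\le k<2n$ form a Vandermonde system of full column rank. They force the signs attached to each nonzero step size to sum to zero, which contradicts $\sum_i\sigma_i\gamma_i=1$. Repeated use of Lemma~\ref{lem:double} therefore cannot give fewer than $2^{J(J+1)/2}$ steps. The exponent $\log^2p$ is sharp for this recursion.
\end{remark}

\section{Splitting methods with forward steps}\label{sec:forward}

Theorem~\ref{thm:rules}(b) applies only when the order is already large compared with $1/\theta$. We first construct forward methods of every order without controlling their length, and then use one of them to start the doubling.

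\subsection{Perturbations of the Lie--Trotter method}

\begin{theorem}[Forward methods of every order]\label{thm:forward}
For every $p\ge1$ and $\eta>0$, there are an integer $N$ and complex numbers $b_{ij}$ with $|Nb_{ij}-1|\le\eta$ such that
\[
\prod_{i=1}^Ne^{F_1/N}e^{b_{i2}F_2}\cdots e^{b_{im}F_m}
\]
has order $p$.
\end{theorem}

\begin{proof}
We discard all terms of degree greater than $p$, so that we work in a finite-dimensional algebra. Let $\fn$ be the ideal generated by $F_2,\dots,F_m$ in the complex Lie algebra generated by $F_1,\dots,F_m$. By the Baker--Campbell--Hausdorff formula, $\exp\fn$ is a normal subgroup of the corresponding nilpotent group.

A \emph{control} is a piecewise constant function $u=(u_2,\dots,u_m)\colon[0,T]\to\C^{m-1}$, for some $T>0$. Put $\langle u\rangle=\sum_{j\ge2}u_jF_j$, and define $U_u$ by
\[
\dot U_u=U_u\,(F+\langle u(t)\rangle),\qquad U_u(0)=1 .
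\]
Since $\langle u\rangle\in\fn$, we have $U_u(T)=e^{\Lambda(u)}e^{TF}$ with $\Lambda(u)\in\fn$. We call $u$ \emph{regular} if the subspace
\[
W(u)=\operatorname{span}\{\Ad_{U_u(t)}F_j:\ 0\le t\le T,\ j\ge2\}\subset\fn
\]
equals $\fn$. A control that begins with a regular control is regular.

\medskip\noindent\emph{Step 1: a regular control exists.}
Choose $u$ such that $\dim W(u)$ is maximal. Appending further pieces to $u$ does not enlarge $W(u)$. Hence $W'=\Ad_{U_u(T)}^{-1}W(u)$ contains
\[
\Ad_{e^{t_1P_1}\cdots e^{t_kP_k}}F_j
\]
for all $k\ge0$, $j\ge2$, $t_i\ge0$ and $P_i\in F+\operatorname{span}\{F_2,\dots,F_m\}$. This expression is a polynomial in $t_1,\dots,t_k$. Its coefficient of $t_1\cdots t_k$ is $\ad_{P_1}\cdots\ad_{P_k}F_j$, which therefore lies in $W'$. The admissible $P_i$ span all the generators, so these brackets span $\fn$. Thus $u$ is regular.

\medskip\noindent\emph{Step 2: two symmetries.}
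We may take $F,F_2,\dots,F_m$ as generators of the algebra. For $\lambda\in\C\setminus\{0\}$, let $\Theta_\lambda$ be the automorphism that fixes $F$ and multiplies $F_2,\dots,F_m$ by $\lambda$. It preserves $\fn$, and $U_{\lambda u}=\Theta_\lambda U_u$. Hence $\Lambda(\lambda u)=\Theta_\lambda\Lambda(u)$, and $\lambda u$ is regular if $u$ is. Similarly, replacing $u$ by $u(\cdot/c)$ on $[0,cT]$ corresponds to the automorphism that multiplies all generators by $c>0$. This also preserves regularity and the property $\Lambda(u)=0$.

\medskip\noindent\emph{Step 3: a small regular control with $\Lambda(u)=0$.}
Suppose that $u$ is regular and $\Lambda(u)\equiv_k0$ with $1\le k\le p$. For $k=1$, Step~1 provides such a control. Let $\omega=e^{2\pi i/(p+1)}$, and let $\tilde u$ be the concatenation of $u,\omega u,\dots,\omega^pu$. Then $\tilde u$ is regular and
\[
e^{\Lambda(\tilde u)}=\prod_{r=0}^p\exp\big(\Ad_{e^{rTF}}\Theta_{\omega^r}\Lambda(u)\big).
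\]
It follows that $\Lambda(\tilde u)\equiv_{k+1}\sum_{r=0}^p\Theta_{\omega^r}\Lambda(u)_k$. Every monomial of $\Lambda(u)_k$ in the generators $F,F_2,\dots,F_m$ contains between $1$ and $p$ letters different from $F$. The sum over $r$ therefore vanishes, and $\Lambda(\tilde u)\equiv_{k+1}0$.

After $p$ repetitions, we have a regular control with $\Lambda(u)=0$. By Step~2, we may assume that $T=1$ and $|u_j(t)|\le\eta/2$ for all $j$ and $t$.

\medskip\noindent\emph{Step 4: discretization.}
Since $\Lambda(u)=0$, the variation of constants formula shows that the derivative of $\Lambda$ at $u$ in the direction $w$ is $\int_0^1\Ad_{U_u(t)}\langle w(t)\rangle\,dt$. By regularity, these integrals span $\fn$. Hence there are controls $w_1,\dots,w_M$ on $[0,1]$, with $M=\dim\fn$, such that the holomorphic map
\[
\Phi(\xi)=\Lambda(u^\xi),\qquad u^\xi=u+\sum_l\xi_lw_l,\quad \xi\in\C^M,
\]
has $\Phi(0)=0$ and an invertible derivative $\Phi'(0)$. Choose $\varrho>0$ so small that, for $|\xi|\le\varrho$,
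\[
|u_j^\xi(t)|\le\eta\quad\text{and}\quad|\xi-\Phi'(0)^{-1}\Phi(\xi)|\le\varrho/2 .
\]

Let $S_N(\xi)$ be the product in the statement with $b_{ij}=\int_{(i-1)/N}^{i/N}(1+u_j^\xi(t))\,dt$. Then $|Nb_{ij}-1|\le\eta$. Since $F-F_1\in\fn$, we can write $S_N(\xi)=e^{\Phi_N(\xi)}e^F$ with a continuous map $\Phi_N$ into $\fn$. The $i$-th factor of $S_N(\xi)$ differs by $O(N^{-2})$ from the propagator of $U_{u^\xi}$ over the $i$-th subinterval. Thus $\Phi_N\to\Phi$ uniformly on the ball $|\xi|\le\varrho$.

For large $N$, the map $\xi\mapsto\xi-\Phi'(0)^{-1}\Phi_N(\xi)$ sends this ball into itself. At a fixed point, which exists by Brouwer's theorem, $\Phi_N(\xi)=0$. This means that $S_N(\xi)$ has order $p$.
\end{proof}

\subsection{Short methods in a sector}

\begin{theorem}[Forward methods of quasi-polynomial length]\label{thm:sector}
Let $0<\theta<\pi/2$. There is a constant $s_0$, depending only on $\theta$ and $m$, with the following property. For every $p\ge2$, there is a splitting method of order $p$ with all coefficients in $\Sigma_\theta$ and length at most
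\[
s_0\exp\big(C\theta^{-1}\log^2p\big).
\]
\end{theorem}

\begin{proof}
Let $j_0$ be the least integer with $2^{j_0}\ge3840/\theta$. Theorem~\ref{thm:forward} with $\eta=\sin(\theta/2)$ gives a method $S\equiv_{2^{j_0}}e^F$ with coefficients in $\Sigma_{\theta/2}$. Let $s_0$ be its length, and put $J=\lfloor\log_2p\rfloor$. If $J<j_0$, then $S$ already has order $p$.

Otherwise, define
\[
\theta_j=\frac\theta8\Big(2^{j_0-j}+\frac1J\Big),\qquad j_0\le j\le J .
\]
Then $\sum_j\theta_j\le\theta/2$. Since $\sin\theta_j\ge\theta_j/2$, we also have
\[
\frac{240}{\sin\theta_j}\le\min\Big\{2^j,\ \frac{3840\,J}\theta\Big\}.
\]
We may therefore apply successively the rules of Theorem~\ref{thm:rules}(b) with $n=2^j$ and angle $\theta_j$, for $j=j_0,\dots,J$. By Lemma~\ref{lem:double}, the result has order at least $2^{J+1}-1\ge p$. Each of its coefficients is a product of a coefficient of $S$ and one step size from each rule, so it lies in $\Sigma_\theta$. Its length is at most
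\[
s_0\prod_{j=j_0}^JC_02^{9j}e^{3840J/\theta}\le s_0\exp(CJ^2/\theta).\qedhere
\]
\end{proof}

\section{Error bounds and applications}\label{sec:appl}

From now on, $F_1,\dots,F_m$ are linear operators on a finite-dimensional complex vector space. The next bound is of a standard type; compare \cite{HO2}. We include it because its constants depend on the method only through the order and the variation, and not through the length.

\begin{theorem}[Global error]\label{thm:error}
Let $S$ have order $p$ and variation at most $V$. Let $\norm\cdot_0,\dots,\norm\cdot_{p+1}$ be norms, and let $\lambda_j,\omega_j\ge0$ satisfy
\[
\norm{F_jx}_{k-1}\le\lambda_j\norm x_k\quad(1\le k\le p+1),\qquad
\norm{e^{zF_j}x}_k\le e^{\omega_j|z|}\norm x_k\quad(0\le k\le p+1).
\]
The second bound is required whenever $z$ is a nonnegative multiple of $1$ or of a coefficient attached to $F_j$. Put $\lambda=\sum_j\lambda_j$ and $\omega=\sum_j\omega_j$. Then, for $T=Mh$ with $h>0$ and $M\in\mathbb N$,
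\[
\norm{S(h)^Mx-e^{TF}x}_0\le2M\,e^{V\omega T}\,\frac{(V\lambda h)^{p+1}}{(p+1)!}\,\norm x_{p+1}.
\]
\end{theorem}

\begin{proof}
By Leibniz' rule,
\[
\Big\|\frac{d^{p+1}}{dh^{p+1}}S(h)x\Big\|_0
\le\Big(\sum_i|a_i|\lambda_{j_i}\Big)^{p+1}e^{h\sum_i|a_i|\omega_{j_i}}\norm x_{p+1}
\le(V\lambda)^{p+1}e^{V\omega h}\norm x_{p+1}.
\]
The Lie--Trotter product formula gives $\norm{e^{tF}x}_k\le e^{\omega t}\norm x_k$ for $t\ge0$. Since $V\ge1$, the same derivative bound holds for $e^{hF}x$. The derivatives of $S(h)$ and $e^{hF}$ at $h=0$ agree up to order $p$, so Taylor's theorem gives the claim for $M=1$. The general case follows from
\[
S(h)^M-e^{TF}=\sum_{i=0}^{M-1}S(h)^{M-1-i}\big(S(h)-e^{hF}\big)e^{ihF}
\]
and $\norm{S(h)x}_0\le e^{V\omega h}\norm x_0$.
\end{proof}

\subsection{Application to Schr\"odinger equations}

\begin{corollary}[Cost of unitary splitting]\label{cor:unitary}
Let $F_1,\dots,F_m$ be skew-Hermitian matrices and $\lambda=\sum_j\norm{F_j}_2>0$. For $T>0$ and $0<\varepsilon\le1/2$, put $M=\lceil2\lambda T\rceil$ and $p=\lceil\log_2(2M/\varepsilon)\rceil$. There is a product of at most
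\[
m\,M\exp(C\log^2p)
\]
unitary factors $e^{aF_j}$, with $a\in\R$, that approximates $e^{TF}$ within $\varepsilon$ in the spectral norm.
\end{corollary}

\begin{proof}
Take the method of Theorem~\ref{thm:real} with variation at most $2$, and let $h=T/M$. Apply Theorem~\ref{thm:error} with all norms Euclidean and $\omega=0$. Since $2\lambda h\le1$, the error is at most $2M/(p+1)!\le2M\,2^{-p}\le\varepsilon$.
\end{proof}

The overhead over $mM$ is $\exp(O((\log\log(M/\varepsilon))^2))$. With Suzuki's methods at their optimal order, the corresponding bound is $\exp(O(\sqrt{\log(M/\varepsilon)}))$ \cite{BACS}.

\subsection{Application to Sylvester-like equations}

Consider \eqref{eq:model} for complex matrices with a linear $\cG$, and let $F_1=\cL$ and $F_2=\cG$. Let $\norm\cdot$ be the Frobenius norm and $\norm X_k=\norm{(I-\cL)^kX}$. We choose a method of order $p$ with variation at most $2$ as follows.
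\begin{itemize}
\item If $\cL$ is self-adjoint and negative semidefinite, we use Theorem~\ref{thm:forward} with $\eta\le1$ or Theorem~\ref{thm:sector} with $\theta\le\pi/3$.
\item If $\cL$ is skew-adjoint, we use Theorem~\ref{thm:real} or Theorem~\ref{thm:forward} with $\eta\le1$.
\end{itemize}
The low-rank method starts from a matrix $Y_0$ of rank at most $r$. It applies the factors of $S(h)$ in turn, and it truncates to rank $r$ after each factor $e^{a_ih\cG}$. The factors $e^{a_ih\cL}$ need no truncation. Let $Y_M$ be the result after $M$ steps.

\begin{corollary}[Low-rank splitting of order $p$]\label{cor:lowrank}
Suppose that $\norm{\cG X}_k\le g\norm X_k$ for $0\le k\le p+1$. Suppose also that the truncation after each factor $e^{a_ih\cG}$ changes its argument by at most $|a_i|h\varepsilon_r$. Then, for $T=Mh$,
\[
\norm{Y_M-X(T)}\le e^{2gT}\Big(\norm{Y_0-X(0)}+2T\varepsilon_r+2T\,\frac{(2+2g)^{p+1}}{(p+1)!}\,h^p\norm{X(0)}_{p+1}\Big).
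\]
\end{corollary}

\begin{proof}
The operator $\cL$ is normal with spectrum in the closed left half-plane. Hence $\norm{\cL X}_{k-1}\le\norm X_k$ and $\norm X_{k-1}\le\norm X_k$. By the choice of the method, every flow of $\cL$ that occurs is a contraction in each of these norms. Theorem~\ref{thm:error} with $\lambda=1+g$, $\omega=g$ and $V=2$ therefore bounds $\norm{S(h)^MX(0)-X(T)}$ by the last term.

It remains to compare $Y_M$ with $S(h)^MX(0)$. The truncation errors sum to at most $2T\varepsilon_r$. Each of them, like the initial error, is amplified by at most $e^{2gT}$.
\end{proof}

The hypothesis on the truncations is a discrete counterpart of the tangent space assumption in \cite{CV}; a similar one is used in \cite{LCK}. The bound involves neither $\norm\cL$ nor the small singular values, and the constant in front of $\varepsilon_r$ is the same for all orders.

\section{Conclusion and future works}\label{sec:concl}

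We have shown that splitting methods of order $p$ exist with $\exp(O(\log^2p))$ flows, both with real steps and with steps in an arbitrarily narrow sector around the positive real axis. Every order can also be reached while one operator takes only positive real steps.

These are existence results. The coefficients come from topological theorems, and our constants are far too large to compete with optimized methods at the orders in current use. It would be useful to solve the $n(n+1)/2$ equations of Lemma~\ref{lem:double} numerically with few steps. In addition, Corollary~\ref{cor:lowrank} is uniform under mesh refinement only if $g$ and $\norm{X(0)}_{p+1}$ are. This is natural for smooth periodic problems, but boundary conditions can violate it and cause order reduction. The exponential methods of \cite{CV} do not need this hypothesis on $\cG$.

Two questions remain open. The first is whether polynomial length is possible; by Remark~\ref{rem:limit}, this would require more than repeated doubling. The second is whether quasi-polynomial length is compatible with positive real steps for $F_1$.

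\appendix
\section{Proof of the equal weights lemma}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:design}]
Let $P$ be the convex hull of $v(X)$. It is compact, and the hypothesis states in terms of support functions that $-P\subset KP$. In particular, $0\in P$. The claim is trivial if $v=0$. Otherwise, we replace $\R^M$ by the span of $v(X)$, which can only decrease $M$. Since $0\in P$, the differences $v(x')-v(x)$ then span $\R^M$.

Choose pairs $(x_l,x_l')$, $1\le l\le M$, such that the vectors $d_l=v(x_l')-v(x_l)$ maximize $|\det(d_1,\dots,d_M)|$. We use them as a basis, and we write $|\cdot|$ for the maximum norm of the coordinates. By Cramer's rule, $|v(x')-v(x)|\le1$ for all $x,x'\in X$. By convexity, $|y|\le1$ for all $y\in P-P$.

Put $\kappa=2M$, and let $\pi_l\colon[0,1]\to X$ be a path from $x_l$ to $x_l'$. For $s\in[-\kappa,\kappa]$, write $s+\kappa=i+\alpha$ with $i\in\{0,\dots,2\kappa-1\}$ and $\alpha\in[0,1]$, and define
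\[
g_l(s)=i\,v(x_l')+v(\pi_l(\alpha))+(2\kappa-1-i)\,v(x_l).
\]
This is a well-defined continuous function of $s$, and each value is a sum of $2\kappa$ values of $v$. Moreover,
\[
g_l(s)-\kappa\big(v(x_l)+v(x_l')\big)-s\,d_l=v(\pi_l(\alpha))-(1-\alpha)v(x_l)-\alpha v(x_l')\in P-P .
\]

Let $w=\kappa\sum_l(v(x_l)+v(x_l'))$, so that $w\in2\kappa MP$. Let $\nu'=\nu-2\kappa M$, so that $\nu'\ge2\kappa MK$. Then $-w\in2\kappa MKP\subset\nu'P$. By Carath\'eodory's theorem,
\[
-w=\sum_{i=0}^M\beta_iv(y_i),\qquad y_i\in X,\quad\beta_i\ge0,\quad\sum_i\beta_i=\nu' .
\]
Take $\lfloor\beta_i\rfloor$ copies of each $y_i$, and complete them to $\nu'$ points with further copies of $y_0$. The sum $w'$ of the values of $v$ at these points satisfies
\[
|w'+w|=\Big|\sum_{i=1}^M(\beta_i-\lfloor\beta_i\rfloor)\big(v(y_0)-v(y_i)\big)\Big|\le M .
\]

For $s\in[-\kappa,\kappa]^M$, the vector $G(s)=w'+\sum_lg_l(s_l)$ is a sum of exactly $\nu$ values of $v$. In the chosen coordinates, the estimates above give $|G(s)-s|\le2M=\kappa$. The continuous map $s\mapsto s-G(s)$ therefore sends the cube $[-\kappa,\kappa]^M$ into itself. By Brouwer's theorem it has a fixed point, at which $G(s)=0$.
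\end{proof}

\end{document}
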